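\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\bv}{\mathbf v}
\newcommand{\sd}{\mathsf d}
\newcommand{\sep}{\mathsf s}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\Re}{\operatorname{Re}}

\title[Explicit spectral gaps for Anosov subgroups]{Explicit spectral gaps for the Axiom A flows of Hitchin and Borel Anosov subgroups}
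\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Delarue, Monclair and Sanders proved that the Axiom A flow of an irreducible projective Anosov subgroup mixes exponentially, at an unspecified rate. For every Hitchin subgroup we give a formula for a rate which holds up to finitely many resonances. For the measure of maximal entropy it is half the entropy times a ratio read off from the limit cone, and it is optimal on the Fuchsian locus. The same number gives an essential spectral gap for the Ruelle zeta function and an explicit error term in the prime orbit theorem. More generally, we treat smooth potentials on all free or surface Borel Anosov subgroups in terms of a non-concentration exponent. The proof rests on a fractal uncertainty principle with square root cancellation.
\end{abstract}
\maketitle

\section{Introduction}

On a closed hyperbolic surface one knows both that the geodesic flow mixes exponentially and how fast. Correlations of smooth observables are finite sums of exponential polynomials up to an error $O(e^{-(1/2-\eps)t})$. The finitely many terms come from small eigenvalues and may decay arbitrarily slowly. The number $1/2$, the \emph{essential spectral gap}, is always half the entropy.

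Exponential mixing was carried to higher rank by Delarue, Monclair and Sanders \cite{DMS}. Let $V=\R^d$, and let $\lambda_1\geq\dots\geq\lambda_d$ be the logarithms of the moduli of the eigenvalues. To a torsion-free projective Anosov subgroup $\Gamma<\SL(V)$ they attach an Axiom A flow $(\mathcal M_\Gamma,\phi^t)$ with one basic set $\mathcal K_\Gamma$ and with periods $\lambda_1(\gamma)$. For irreducible $\Gamma$ they obtain exponential mixing of Gibbs states, a spectral gap for the zeta function, and a power saving in the prime orbit theorem \cite[Thms.~C, D, E]{DMS}.

These rates come from the method of Dolgopyat \cite{Dol} and Stoyanov \cite{Sto}, and their size is not specified. The same is true in the work of Pollicott--Sharp \cite{PS} on Hitchin subgroups. Chow--Sarkar \cite{CS} treat Zariski dense Anosov subgroups, with constants depending on the group in an unspecified way. They ask how the gap depends on the limit set and the limit cone, and how it behaves under deformation. In rank one, Jakobson--Naud \cite{JN} conjectured that the essential gap of a convex cocompact surface is half the entropy. Bourgain--Dyatlov \cite{BD} obtained a gap depending only on the entropy, and Cohen--Dyatlov \cite{CD} an explicit one for entropy near $1/2$. We know of no explicit gap in the literature for Zariski dense Hitchin subgroups with $d\geq3$.

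Fix $U\in C^\infty(\mathcal M_\Gamma,\R)$. Let $\mu_U$ be its Gibbs state on $\mathcal K_\Gamma$, $\Pr(U)$ its pressure, and $U_\gamma$ its average over the closed orbit of $\gamma\neq e$. Write $h=\Pr(0)$ for the entropy, and put
\[
q(\gamma)=\frac{\lambda_1(\gamma)-\lambda_2(\gamma)}{\lambda_1(\gamma)},\quad
q_-=\inf_{\gamma\neq e}q(\gamma),\quad q_+=\sup_{\gamma\neq e}q(\gamma),\quad
\kappa_U=\inf_{\gamma\neq e}\frac{\Pr(U)-U_\gamma}{q(\gamma)} .
\]

\begin{introthm}\label{A}
Let $\Gamma<\SL(V)$ be a Hitchin subgroup and put $\beta_0=\frac12\kappa_Uq_-$, so that
\[
\beta_0=\frac h2\cdot\frac{q_-}{q_+}\qquad\text{when }U=0 .
\]
Then $\beta_0>0$. For every $0<\beta<\beta_0$ there are finitely many $s_j\in\mathbb C$ with $\Re s_j<0$ such that, for all $H_1,H_2\in C^\infty(\mathcal M_\Gamma)$ and $t\geq0$,
\[
\int H_1\cdot(H_2\circ\phi^t)\,d\mu_U=\int H_1\,d\mu_U\int H_2\,d\mu_U+\sum_jP_j(t)e^{s_jt}+O(e^{-\beta t}),
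\]
where the $P_j$ are polynomials depending on $H_1,H_2$.
\end{introthm}

This is a case of a more general statement. A subgroup is \emph{Borel Anosov} if it is projective Anosov in each $\bigwedge^iV$, $0<i<d$. It then has a limit map $(\xi^1\subset\dots\subset\xi^{d-1})$ into the full flag manifold. It has Labourie's \emph{property} (H) if, for all $i$ and all distinct $x,x',p\in\partial_\infty\Gamma$, the sum
\[
\big(\xi^i(x)\cap\xi^{d-i+1}(p)\big)+\big(\xi^i(x')\cap\xi^{d-i+1}(p)\big)+\xi^{d-i-1}(p)
\]
is direct. A \emph{non-concentration exponent} (Definition \ref{def:nc}) bounds the mass that the Gibbs state gives to neighborhoods of certain Schubert hypersurfaces.

\begin{introthm}\label{B}
Let $\Gamma<\SL(V)$ be Borel Anosov, and isomorphic to a non-abelian free group or to the fundamental group of a closed hyperbolic surface. If $\kappa>0$ is a non-concentration exponent of $\mu_U$, then the expansion in Theorem \ref{A} holds with $\beta_0=\frac12\kappa q_-$. Moreover:
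\begin{enumerate}
\item such an exponent exists if every $\bigwedge^iV$ is irreducible;
\item if $\Gamma$ has property {\rm(H)}, then $\kappa_U$ is such an exponent.
\end{enumerate}
\end{introthm}

For $d\leq3$, every non-elementary torsion-free irreducible projective Anosov subgroup falls under case (1), by \cite{CT}.

\subsection{Further consequences}
Consider the product over primitive conjugacy classes
\[
\zeta_{\Gamma,U}(s)=\prod_{[\gamma]}\big(1-e^{-(s-U_\gamma)\lambda_1(\gamma)}\big)^{-1},
\]
which continues meromorphically to $\mathbb C$ by \cite[\S5.1]{DMS}.

\begin{introthm}\label{C}
In the setting of Theorem \ref{A} or \ref{B}, and for every $\beta<\beta_0$, the function $\zeta_{\Gamma,U}$ has only finitely many zeros and poles in $\Re s\geq\Pr(U)-\beta$.
\end{introthm}

On the Fuchsian locus of a Hitchin component, with $U=0$, we have $\beta_0=h/2$. This value cannot be increased (Section \ref{sec:ex}).

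Let $N_\Gamma(t)$ count the primitive classes with $\lambda_1\leq t$, and put $\mathrm{Li}_s(t)=\int_1^te^{su}\,du/u$.

\begin{introthm}\label{D}
In the same setting with $U=0$, let $s_j$ be the poles and zeros of $\zeta_{\Gamma,0}$ with $\Re s_j>h-\beta_0/4$. Let $m_j$ be their orders, counted positively for poles. Then
\[
N_\Gamma(t)=\sum_jm_j\,\mathrm{Li}_{s_j}(t)+O\big(e^{(h-\beta_0/4)t}\big).
\]
\end{introthm}

\subsection{On the proofs}
The reduction of a spectral gap to a fractal uncertainty principle is due to Dyatlov--Zahl \cite{DZa}, and for transfer operators to Dyatlov--Zworski \cite{DZw}. Our version, Theorem \ref{thm:fup}, bounds a kernel $e^{itF(x)G(y)}$ by $|t|^{-\kappa/2+\eps}$. The kernel factors into kernels of lower frequency, as for the discrete Cantor sets of Dyatlov--Jin \cite{DJ}. We show that any exponent below $\kappa/2$ improves itself, because the early factors randomize the frequency seen by the later ones. Arguing at a critical exponent is inspired by Shmerkin \cite{Shm}.

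The randomization is a property of the cocycle $\lambda_1-\lambda_2$, and it must hold for arbitrary product measures with a density bound. We derive it from sum-product estimates, following \cite{BD} and Li \cite{Li2}. Higher rank brings a difficulty: these measures may see only a small Zariski closure, so the contributions of two simple roots may cancel. An induction along the simple roots deals with this.

\subsection{Beyond Borel Anosov}
We do not treat projective Anosov subgroups which are not Borel Anosov. In particular the Benoist--Hilbert flow is not covered. We do not locate the finitely many $s_j$. When $q_-<q_+$, we do not know whether the essential gap of a Hitchin subgroup is still $h/2$.

\subsection{Roadmap}
Section \ref{sec:pre} sets up coordinates. Section \ref{sec:root} proves the randomization statement, and Section \ref{sec:fup} the uncertainty principle. The expansion of correlations is proved in Section \ref{sec:mix}, and Theorems \ref{C} and \ref{D} in Section \ref{sec:zeta}. Section \ref{sec:ex} finds non-concentration exponents and completes Theorems \ref{A} and \ref{B}.

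\section{Preliminaries and Background}\label{sec:pre}

Throughout, $\Gamma$ is as in Theorem \ref{B}. We use the following standard facts \cite{Lab,BPS}. The limit map is H\"older for a visual metric, and distinct points have transverse flags. The resulting splitting into lines is dominated. Finally, $\lambda_i-\lambda_{i+1}$ is bounded below by a positive constant on $\Gamma\setminus\{e\}$.

\subsection{Coding}
Fix a Markov coding. It consists of a finite strongly connected directed graph, a label $g_e\in\Gamma$ for each edge, and disjoint compact sets $I_j^+,I_j^-\subset\partial_\infty\Gamma$ with non-empty interior for each vertex. These satisfy
\[
I_j^+=\bigcup_{e:j\to j'}g_eI_{j'}^+,\qquad I_{j'}^-=\bigcup_{e:j\to j'}g_e^{-1}I_j^-,
\]
with disjoint interiors in each union. Paths are uniform quasigeodesics. Bi-infinite paths code the flow lines in a bounded-to-one way, and they code primitive closed orbits bijectively with finitely many exceptions.

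For a free group one takes reduced words. For a surface group one takes Ratner's Markov rectangles \cite{Rat} for the geodesic flow of a hyperbolic metric. The $I_j^\pm$ are then arcs, and the exceptional closed orbits come from their endpoints.

A \emph{word} is a finite path. In matrix formulas it stands for the product of its labels. A \emph{future} $x$ is a right-infinite path, a \emph{past} $p$ is a left-infinite path, and $\sigma$ is the shift. We write only admissible concatenations. Futures and pasts determine points of $I_j^+$ and $I_j^-$, denoted by the same letters. Thus $wx$ gives $w\cdot x$ and $pw$ gives $w^{-1}\cdot p$.

Let $[w]$ be the set of futures starting with $w$. At each vertex fix a future $x_j$ and a past $p_j$ lying in the interiors of $I_j^+$ and $I_j^-$. Put $w^+=wx_j$ and $w^-=p_jw$, for the appropriate $j$. Two futures, or two pasts, agreeing on exactly $n$ edges from the origin are at distance $\vartheta^n$, where $\vartheta<1$ is close to $1$.

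\subsection{Gauss coordinates}
Choose $P_x,Q_p\in\mathrm O(d)$, Lipschitz in $x$ and $p$, such that the first $i$ columns of $P_x$ span $\xi^i(x)$ and the first $i$ rows of $Q_p$ annihilate $\xi^{d-i}(p)$. Let $\bv_x$ be the first column of $P_x$ and $\alpha_p$ the first row of $Q_p$. If $px$ is admissible, transversality gives a Gauss decomposition $Q_pP_x=N^-DN^+$ whose factors and their inverses are bounded. Set
\[
F_i^p(x)=N^-_{i+1,i},\qquad G_i^x(p)=N^+_{i,i+1},\qquad \sd_i(p,x)=D_{i+1}/D_i .
\]
The matrix $Q_pwQ_{pw}^{-1}$ is lower triangular, and $P_{wx}^{-1}wP_x$ is upper triangular. Let $\chi_i(p,w)$ and $\chi_i^*(w,x)$ be the ratios of their $(i+1)$-st to their $i$-th diagonal entries. These are multiplicative cocycles, and
\begin{equation}\label{eq:affine}
F_i^p(wx)=c(p,w)+\chi_i(p,w)F_i^{pw}(x),\qquad
G_i^x(pw)=c^*(w,x)+\chi_i^*(w,x)G_i^{wx}(p).
\end{equation}
Write $\Delta_i$ for the $i$-th leading principal minor, and put
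\[
\Lambda_i(p,w,x)=\log|\Delta_i(Q_pwP_x)|,\qquad \ell_i=\Lambda_{i+1}-2\Lambda_i+\Lambda_{i-1}.
\]
Then $\Lambda_0=\Lambda_d=0$, and
\begin{equation}\label{eq:ell}
e^{\ell_i(p,w,x)}=|\chi_i(p,w)\sd_i(pw,x)|=|\sd_i(p,wx)\chi_i^*(w,x)| .
\end{equation}
By bounded distortion, $\log|\chi_i|$, $\log|\chi_i^*|$ and $\Lambda_i$ are Lipschitz in $p$ and $x$, uniformly in $w$. With $r_i(w)=\max_p|\chi_i(p,w)|$, this and domination give
\[
|\chi_i(p,w)|\asymp|\chi_i^*(w,x)|\asymp r_i(w),\quad r_i(uw)\asymp r_i(u)r_i(w),\quad C^{-|w|}\lesssim r_i(w)\lesssim\vartheta^{|w|}.
\]
We omit the index of $F,G,\sd,\chi,\chi^*,r$ when it is $1$.

By triangularity, $\Lambda_i(p,uwv,x)-\Lambda_i(pu,w,vx)$ is a function of $(p,u)$ plus a function of $(v,x)$. Changing one $w_j$ at a time, we deduce that for fixed words $\sep_0,\dots,\sep_k$,
\begin{equation}\label{eq:sep}
\Lambda_i(p,\sep_0w_1\sep_1\cdots w_k\sep_k,x)=\mathrm{const}+\sum_j\Lambda_i(\sep_{j-1}^-,w_j,\sep_j^+)+O\big(k\vartheta^{\min|\sep_j|}\big).
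\end{equation}

\begin{lem}\label{lem:box}
Let $\square\Lambda_i=\Lambda_i(p,w,x)-\Lambda_i(p',w,x)-\Lambda_i(p,w,x')+\Lambda_i(p',w,x')$. Then
\[
\square\Lambda_i=\frac{\chi_i(p,w)}{\sd_i(p,wx)}\big(G_i^{wx}(p')-G_i^{wx}(p)\big)\big(F_i^{pw}(x')-F_i^{pw}(x)\big)+O\big(r_i(w)\vartheta^{|w|}\big).
\]
For $i=1$ the error is a smooth function of $(\bv_{x'},\alpha_{p'})$, each derivative of which obeys the same bound.
\end{lem}
\begin{proof}
Let $N^+,\tilde N^+$ be the upper unipotent factors of $Q_pP_{wx}$ and $Q_{p'}P_{wx}$. Let $N^-,\tilde N^-$ be the lower unipotent factors of $Q_{pw}P_x$ and $Q_{pw}P_{x'}$. The matrix $E=N^+P_{wx}^{-1}wQ_{pw}^{-1}N^-$ is both lower and upper triangular, and $E_{i+1}/E_i=\chi_i(p,w)/\sd_i(p,wx)$. With $n^+=\tilde N^+(N^+)^{-1}$ and $n^-=(N^-)^{-1}\tilde N^-$ we get
\[
\square\Lambda_i=\log\big|\Delta_i(n^+En^-)/\Delta_i(E)\big| .
\]
Expand by the Cauchy--Binet formula. The index sets $\{1,\dots,i\}$ and $\{1,\dots,i-1,i+1\}$ contribute $1$ and the main term. Every other set contributes $O(r_i(w)\max_jr_j(w))$. For $i=1$ only the entries $n^+_{1j}$ and $n^-_{j1}$ occur. These are fractional linear in $\alpha_{p'}$ and $\bv_{x'}$, with denominators bounded below.
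\end{proof}

The matrix $E$ represents $w$ in two uniformly non-degenerate bases. Hence $\bv_{wx}$ and $\alpha_{pw}$ vary by $O(r(w))$ as $x$ and $p$ vary.

\subsection{Gibbs states}
In the model of \cite{DMS}, the flow is $[v:\alpha]\mapsto[e^tv:e^{-t}\alpha]$. The map
\[
(p,x,t)\longmapsto[e^t\bv_x:e^{-t}\alpha_p/\alpha_p(\bv_x)]
\]
codes $\mathcal K_\Gamma$. It identifies $(p,ex,t)$ with $(pe,x,t-\tau(ex))$, where $\tau(ex)=\log\|g_e\bv_x\|$. Let $\cC$ be the Banach space of functions of the future with norm
\[
\|f\|_\cC=\sup|f|+\sup_wr(w)^{-1/2}\osc_{[w]}f .
\]

The measure $\mu_U$ is the normalized image of $\mu\otimes dt$, where $\mu$ is the equilibrium state of $\int_0^\tau(U-\Pr(U))\,dt$ on the shift \cite{BR,PP}. Sinai's series replaces this potential by a cohomologous function $\psi$ of the future. If $w=w'w''$, the $|w'|$-th term of that series oscillates by $O(\min(r(w'),r(w'')))$ on $[w]$. Hence $\psi\in\cC$. We normalize $\psi$ so that $\sum_ee^{\psi(ex)}=1$.

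Let $\mu^+$ and $\mu^-$ be the laws of the future and the past. Put $\mu(w)=\mu^+[w]$ and $\psi_w(x)=\sum_{k<|w|}\psi(\sigma^kwx)$. For sets $S$ of admissible continuations, the Gibbs property reads
\[
\mu^+(wS)\asymp\mu(w)\mu^+(S),\qquad\mu^-(Sw)\asymp\mu(w)\mu^-(S),\qquad\|e^{\psi_w}\|_\cC\asymp\mu(w).
\]
Close up $w$ by a path of bounded length to a loop $\gamma$. Then
\begin{equation}\label{eq:loop}
\mu(w)\asymp e^{-(\Pr(U)-U_\gamma)\lambda_1(\gamma)},\qquad r(w)\asymp e^{-q(\gamma)\lambda_1(\gamma)},\qquad\|w\bv_x\|\asymp e^{\lambda_1(\gamma)}\lesssim r(w)^{-1/q_-}.
\end{equation}

\begin{definition}\label{def:nc}
A number $\kappa>0$ is a \emph{non-concentration exponent} if there is $C$ with the following property. For all $i$, all pasts $p$, all $\rho,\rho'>0$ and all intervals $J$ of length $\rho'$, the words $u$ with
\[
\rho\leq r(u)\leq2\rho,\qquad\rho'\leq r_i(u)\leq2\rho',\qquad F_i^p(ux)\in J\ \text{ for some }x
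\]
satisfy $\sum\mu(u)\leq C\rho^\kappa$. We require the same for all futures $z$, with the last condition replaced by $G_i^z(yu)\in J$ for some past $y$.
\end{definition}

We fix such an exponent until Section \ref{sec:ex}. Taking $i=1$ gives
\begin{equation}\label{eq:frost}
\mu^+\{F^p\in J\}\lesssim|J|^\kappa,\qquad\mu(u)\lesssim r(u)^\kappa .
\end{equation}
In particular $\kappa\leq1$ and $\kappa\leq\kappa_U$.

For $R\geq1$, let $\cX_R$ be the set of non-empty words with $r\leq1/R$ which have no shorter prefix of this kind. Define $\cY_R$ in the same way with suffixes. These words are called \emph{blocks}, and they satisfy $r\asymp1/R$. Every future factors uniquely as $u_1u_2\cdots$ with $u_j\in\cX_R$, and every past as $\cdots v_2v_1$ with $v_j\in\cY_R$.

\section{The First Simple Root along a Chain}\label{sec:root}

Fix $0<\eta\leq1/2$. In this section and the next, the number of blocks is fixed while $R\to\infty$. Implied multiplicative constants may depend on that number, but constants in exponents do not.

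\begin{definition}
A \emph{chain} with $N$ blocks consists of a past $p$, a future $x$, sets $S_1,\dots,S_N\subset\cX_R$ and measures $\pi_j$ on $S_j$, such that:
\begin{enumerate}
\item all paths $pu_1\cdots u_Nx$ with $u_j\in S_j$ are admissible;
\item each $r_i$ is constant up to a factor $2$ on each $S_j$;
\item $\pi_j$ has mass at most $1$, and $\pi_j(u)\leq R^{\kappa-\eta}\mu(u)$.
\end{enumerate}
We put $\pi=\prod\pi_j$ and regard $\Lambda_i,\ell_i$ as functions of $u_1\cdots u_N$. A set $B\subset\R$ is \emph{thin on} $[n_0,n]$ if, for each integer $m\in[n_0,n]$, it is covered by $R^{(1-\eta)m}$ intervals of length $R^{-m}$.
\end{definition}

\begin{prop}\label{prop:thin}
There is $\eps>0$ such that the following holds for all integers $n\geq1/\eps$ and $N\geq n/\eps$, and all large $R$. For every chain with $N$ blocks and every $B$ which is thin on $[\eps n,n]$, we have $\pi(\ell_1\in B)\leq R^{-\eps n}$.
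\end{prop}

Freezing the blocks outside a segment yields a shorter chain, whose $\Lambda_i$ differ from the original ones by constants. For a segment $u$ of $l$ blocks, Definition \ref{def:nc} gives
\begin{equation}\label{eq:spread}
\pi\{u:F_i^{p}(ux)\in J\}+\pi\{u:G_i^{x}(pu)\in J\}\lesssim R^{-\eta l}\qquad\text{if }|J|\leq R^{-Cl},
\end{equation}
uniformly in the admissible $p$ and $x$.

We use the following consequence of Cauchy--Schwarz. Let $S$ have measure $m$ in a product of $k$ spaces of mass at most $1$, and choose two points independently in each factor. Then the event that all $2^k$ resulting points lie in $S$ has measure at least $m^{2^k}$.

\subsection{Non-concentration of the simple roots}
The next proof is a form of escape from subvarieties, in the spirit of \cite{EMO}.

\begin{lem}\label{lem:root}
There is $\delta_1\in(0,1)$ such that, for $m\geq1/\delta_1$ and large $R$, every chain with at least $m$ blocks satisfies $\pi(\ell_i\in J)\leq R^{-\delta_1m}$ for all $i$ and all intervals $J$ of length $R^{-m}$.
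\end{lem}
\begin{proof}
Let $W=(\bigwedge^{i-1}V\otimes\bigwedge^{i+1}V)\oplus(\bigwedge^iV)^{\otimes2}$ and $k=\dim W+1$. Freeze all but $k$ consecutive segments $w_1,\dots,w_k$ of $l$ blocks each, and put $T=R^l$. Let $S$ be the event that $\ell_i\in J$ and that $\Delta_{i-1}\Delta_{i+1}$ has a given sign. If $S$ is non-empty, there is $t$ with $T^{-C}\leq|t|\lesssim1$ such that
\[
f(g)=(\Delta_{i-1}\Delta_{i+1}-t\Delta_i^2)(Q_pgP_x)
\]
satisfies $|f|\leq T^C|J|$ on $S$. This is a matrix coefficient of $W$, say $f(g)=\langle\omega,gz\rangle$.

Choose two copies $w_j,w_j'$ of each segment and put
\[
g_j=w_j^{-1}w_j',\qquad f_{j,n}=f(w_1\cdots w_j\,g_j^n\,w_{j+1}\cdots w_k).
\]
Let $f_{\max}$ be the maximum of $|f|$ over the $2^k$ words formed from the copies. We claim that
\begin{equation}\label{eq:null}
\min_j\max_{0\leq n<k}|f_{j,n}|\leq T^Cf_{\max}^{\,c}.
\end{equation}
To see this, let $\omega,z$ be arbitrary complex vectors and $w_j,w_j'$ arbitrary invertible operators, and suppose $f_{\max}=0$. Put $W_{k+1}=\mathbb Cz$ and $W_j=w_jW_{j+1}+w_j'W_{j+1}$. For some $j$ we have $\dim W_j=\dim W_{j+1}$. Then $g_j$ preserves $W_{j+1}$, so $f_{j,n}=0$ for all $n$. By the Nullstellensatz, a power of each product $\prod_jf_{j,n_j}$ lies in the ideal generated by the $2^k$ values of $f$. In our situation all entries and inverse determinants are $O(T^C)$, and \eqref{eq:null} follows.

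Now let $y_j=pw_1\cdots w_j$ and $z_j=w_{j+1}\cdots w_kx$. By \eqref{eq:spread} and H\"older continuity, outside a set of copies of measure $O(T^{-\eta})$, each $g_j$ moves both $y_j$ and $z_j$ by at least $T^{-C}$ in $\partial_\infty\Gamma$. Since $g_j$ is $T^C$-bi-Lipschitz, these points are at distance at least $T^{-C}$ from its fixed points $g_j^\pm$.

Any two boundary points at distance $\rho$ are moved to definite distance by an element of length $O(1+|\log\rho|)$. So transversality gives
\[
|\Delta_i(Q_{y_j}P_{g_j^+})|,\ |\Delta_i(Q_{g_j^-}P_{z_j})|\geq T^{-C}.
\]
The top eigenvalue of $g_j$ on $W$ is simple and belongs to the second summand. By the last bound, its coefficient in the sequence $(f_{j,n})_n$ has modulus at least $T^{-C}$. All other eigenvalues are smaller by a definite factor, so the spectral projector is a polynomial in $g_j$ of degree less than $k$ with bounded coefficients. Hence $\max_{n<k}|f_{j,n}|\geq T^{-C}$ for every $j$.

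If $|J|\leq T^{-C'}$ with $C'$ large, then \eqref{eq:null} shows that the $2^k$ words cannot all lie in $S$. Therefore $\pi(S)^{2^k}\lesssim T^{-\eta}$. Take $C'\geq k$ and $l=\lfloor m/C'\rfloor$.
\end{proof}

\subsection{Induction along the simple roots}
We use the following theorem, due to Bourgain \cite{Bou} in $\R$ and to Li \cite[Thm.~1.1]{Li} in higher dimension. Products of vectors are taken coordinatewise.

\begin{prop}\label{prop:sp}
Let $\delta>0$. There are $l\in\mathbb N$ and $\eps_0>0$ such that the following holds in $\R$ and in $\R^2$, for every $C$ and all sufficiently large vectors $\Xi$. Let $\nu_1,\dots,\nu_l$ be measures of mass at most $1$, carried by vectors whose coordinates have modulus in $[1/C,C]$. Suppose that for $\rho\geq1/|\Xi|$ each $\nu_j$ gives mass at most $|\Xi|^{\eps_0}\rho^\delta$ to the $\rho$-neighborhood of every affine hyperplane. Then
\[
\Big|\int e^{i\langle\Xi,\zeta_1\cdots\zeta_l\rangle}\,d\nu_1(\zeta_1)\cdots d\nu_l(\zeta_l)\Big|\leq|\Xi|^{-\eps_0}.
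\]
\end{prop}

The cited statements concern one probability measure on a cube $[1/2,1]^n$. The form above follows by cutting into dyadic boxes, discarding pieces of small mass, normalizing and polarizing, as in \cite[Prop.~3.2]{BD}.

\begin{proof}[Proof of Proposition \ref{prop:thin}]
For $2\leq k\leq d$, let $(\mathrm S_k)$ be the assertion of the proposition for the events
\[
S=\{\ell_1\in B\}\cap\bigcap_{1<i<k}\{\ell_i-\ell_1\in J_i\},
\]
where the $J_i$ are arbitrary intervals of length $R^{-n}$. We want $(\mathrm S_2)$, and argue by descending induction. When $k=d$, omit Step 1 and every term involving $\ell_k$, $r_k$ or $\chi_k$. Put
\[
\varphi=\Lambda_k-k\Lambda_1=\sum_{i<k}(k-i)\ell_i .
\]
The set $\varphi(S)$ is covered by $O(R^{(1-\eta)n})$ intervals of length $R^{-n}$.

We choose constants in the following order. Let $\eps'$ be the constant of $(\mathrm S_{k+1})$, or $1$ if $k=d$, and put $\delta=\min(\delta_1,\eps'/2)$. Take $l,\eps_0$ from Proposition \ref{prop:sp} for the exponent $\delta/8$. Take an integer $A\geq1/\eps'$ such that words of $Am$ blocks satisfy $\vartheta^{|w|}\leq R^{-2m}$. Put $m_1=\lfloor c_1n\rfloor$ and $m_0=\lfloor c_0m_1\rfloor$, where $(4l+1)Ac_1\leq\eta/4$ and $c_0$ is small in terms of $\Gamma$ and $\eps_0$. The constant $\eps$ is chosen last, so $m_0$ may be assumed large.

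Cut the chain into \emph{runs} of $3An$ blocks. A run begins with a segment $u$ of $m_0$ blocks. This is followed by a \emph{core} $\sep_0w_1\sep_1\cdots w_{2l}\sep_{2l}$, whose segments have $Am_1$ blocks each. The last $An$ blocks form the \emph{buffer}. We will use a number of runs independent of $n$, and freeze the rest of the chain.

\emph{Step 1: popular values.} Given the $\sep_j$, put $Z_j(w_j)=(\ell_k-\ell_1)(\sep_{j-1}^-,w_j,\sep_j^+)$. For an integer $m\in[m_0,m_1]$, call $w_j$ \emph{$m$-popular} if
\[
\pi\{w_j':|Z_j(w_j')-Z_j(w_j)|\leq R^{-m}\}>R^{-\delta m}.
\]
The values of $Z_j$ on such words are covered by $O(R^{\delta m})$ intervals of length $R^{-m}$.

Freeze everything except $w_j$. In the resulting chain, $\ell_k-\ell_1=Z_j+O(R^{-2m_1})$. If $\eps n\leq\eps'm_0$, we may apply $(\mathrm S_{k+1})$ to this chain with $m$ in place of $n$, once for each interval. We get
\[
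\pi(S\cap\{w_j\text{ is $m$-popular}\})\lesssim R^{(\delta-\eps')m}\leq R^{-\eps'm_0/2}.
\]
It remains to bound $\pi'(S)$, where $\pi'$ is $\pi$ restricted to the event that no $w_j$ in any run is popular. Once the $\sep_j$ are frozen, $\pi'$ is still a product over the segments $w_j$ and the other blocks.

\emph{Step 2: cancellation in one run.} Let $R^{\eta n/2}\leq|\xi|\leq R^n$, and freeze everything outside one run, together with its buffer. Extend the core to the right to a segment $w$ such that
\[
R^{3m_1/4}\leq|\xi|\max(r_1(w),r_k(w))\leq R^{7m_1/8}.
\]
This is possible: the middle quantity exceeds $R^{m_1}$ for the core, is below $1$ after $An$ blocks, and changes by at most $R^C$ with each block. By property (2) of a chain, the length of $w$ in blocks can be chosen independently of the random blocks. Let $u'$ consist of the next $m_0$ blocks, and freeze the later ones.

Two applications of Cauchy--Schwarz give
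\[
\Big|\int e^{i\xi\varphi}d\pi'\Big|^4\leq\int e^{i\xi\square\varphi},
\]
where the right side is integrated over $w$ and over two copies each of $u$ and $u'$. Now freeze all variables except $w_1,\dots,w_{2l}$. In Lemma \ref{lem:box}, the factor multiplying $\chi_i$ is then constant up to $O(R^{-2m_1})$. By \eqref{eq:spread}, its modulus is at least $R^{-Cm_0}$ outside a set of frozen variables of measure $O(R^{-\eta m_0})$. Outside that set, \eqref{eq:ell} and \eqref{eq:sep} yield
\[
\xi\square\varphi=\langle\Xi,\zeta_1\cdots\zeta_{2l}\rangle+O(R^{-m_1}),\qquad R^{m_1/2}\leq|\Xi|\leq R^{m_1}.
\]
Here $\zeta_j=(X_j,Y_j)$ depends only on $w_j$, and $|X_j|,|Y_j|\asymp1$. Up to constants, $\log|X_j|$ and $\log|Y_j|$ are the values of $\ell_1$ and $\ell_k$ at $(\sep_{j-1}^-,w_j,\sep_j^+)$. The signs factor too, because the sign of $\chi_i(p,e)$ is locally constant in $p$.

By Lemma \ref{lem:root} and Step 1, each of $X_j$, $Y_j$ and $X_j/Y_j$ lies in a given interval of length $\rho\geq R^{-m_1}$ with measure $O(R^{m_0}\rho^\delta)$. Suppose that, for two copies each of $\zeta_1$ and $\zeta_2$, all four products lie within $\rho$ of a line $aX+bY=c$ with $a^2+b^2=1$. Subtracting and using Cramer's rule gives
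\[
\max\big(|a||X_1-X_1'|,\ |b||Y_1-Y_1'|\big)\cdot|X_2Y_2'-X_2'Y_2|\lesssim\rho .
\]
This event has measure $O(R^{m_0}\rho^{\delta/2})$. So $\zeta_1\zeta_2$ lies within $\rho$ of the line with measure $O(R^{m_0}\rho^{\delta/8})$, and the same holds for each $\zeta_{2j-1}\zeta_{2j}$. As $c_0$ is small, Proposition \ref{prop:sp} applies to these $l$ products. We obtain $|\int e^{i\xi\varphi}d\pi'|\leq R^{-cm_0}$ for one run.

\emph{Step 3: many runs.} Freeze the buffers. By \eqref{eq:sep}, $\varphi$ is a sum of independent contributions of the runs, up to $O(R^{-2n})$. With $\lceil n/(cm_0)\rceil$ runs we get $|\int e^{i\xi\varphi}d\pi'|\lesssim R^{-n}$ for all $\xi$ as in Step 2. For an interval $J$ of length $R^{-n}$ it follows that
\[
\pi'(\varphi\in J)\lesssim R^{-n}\int_{|\xi|\leq R^n}\Big|\int e^{i\xi\varphi}d\pi'\Big|\,d\xi\lesssim R^{-n+\eta n/2}.
\]
Thus $\pi'(S)\lesssim R^{-\eta n/2}$. With Step 1, this proves $(\mathrm S_k)$ for small enough $\eps$.
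\end{proof}

\section{The Uncertainty Principle}\label{sec:fup}

For $t\in\R$, a past $p$ and a future $z$, consider the kernel
\[
K_{t,p,z}(x,y)=e^{itF^p(x)G^z(y)},
\]
defined on futures $x$ following $p$ and pasts $y$ preceding $z$. We write $\|A\|$ for the norm of a kernel $A$ as an operator $L^2(\mu^-)\to L^2(\mu^+)$.

\begin{thm}\label{thm:fup}
For every $\eps>0$ we have $\|K_{t,p,z}\|\lesssim_\eps|t|^{-\kappa/2+\eps}$, uniformly in $p$, $z$ and $|t|\geq1$.
\end{thm}

\subsection{Factorization}
We also use the norms
\[
\col(A)=\sup_y\|A(\cdot,y)\|_{L^2(\mu^+)},\qquad\row(A)=\sup_x\|A(x,\cdot)\|_{L^2(\mu^-)}.
\]
Note that $\|A\|\leq\col(A)$.

A \emph{multiplier} is a function $\sum_nf_n(x)g_n(y)$ with $\sum\|f_n\|_\infty\|g_n\|_\infty\lesssim1$. Multiplying a kernel by it increases the operator norm by at most a constant factor. By Fourier series, $\Psi_x(\iota(y))$ is a multiplier if $\iota$ is a bounded vector-valued map and the $\Psi_x$ are uniformly smooth on a fixed neighborhood of its range. An example is $e^{if(x)g(y)}$ with $f,g$ real and bounded.

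A family of pairs of words $(u,v)$ is \emph{flat} for a real phase $\Phi$ if
\begin{equation}\label{eq:flat}
\Phi(ux,yv)=\Phi(u^+,yv)+\Phi(ux,v^-)-\Phi(u^+,v^-)+\Psi_{u,v}(\bv_x,\alpha_y)
\end{equation}
with uniformly smooth functions $\Psi_{u,v}$.

\begin{lem}\label{lem:fft}
Suppose $\cX_R^j\times\cY_R^k$ is flat for $\Phi$. Let $a'$ depend on the future only through its prefix $u\in\cX_R^j$. Let $a''$ depend on the past only through its suffix $v\in\cY_R^k$. Then
\[
\|a'a''e^{i\Phi}\|\lesssim\max_v\|(a'e^{i\Phi})(\cdot,\cdot\,v)\|\cdot\max_u\|(a''e^{i\Phi})(u\,\cdot,\cdot)\|,
\]
and the same holds for $\col$ and $\row$.
\end{lem}
\begin{proof}
For $\col$ and $\row$ this is the Gibbs property. For the operator norm, expand $e^{i\Psi_{u,v}}$ in a Fourier series. Its coefficients decay rapidly, uniformly in $(u,v)$. So it suffices to bound kernels of the form $A''(ux,v)c(u,v)A'(u,yv)$, where $|c|\leq1$ and
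\[
A'(u,yv)=(a'e^{i\Phi})(u^+,yv),\qquad A''(ux,v)=(a''e^{i\Phi})(ux,v^-).
\]
Such an operator factors through $\ell^2(\mu(u)\mu(v))$: first apply $A'$ for each $v$, then multiply by $c$, then apply $A''$ for each $u$. Finally, by \eqref{eq:flat}, for fixed $v$ the kernel $A'$ is $a'e^{i\Phi}$ times a multiplier. The same is true of $A''$ for fixed $u$.
\end{proof}

We mostly use the iterated form. Suppose that all $\cX_R^j\times\cY_R^{M-j}$ are flat. For $1\leq j\leq M$, let $a_j$ depend only on $u_1\cdots u_j$ and $v_{M+1-j}\cdots v_1$. Then, for each of the three norms,
\begin{equation}\label{eq:fft}
\Big\|e^{i\Phi}\prod_ja_j\Big\|\lesssim\prod_{j=1}^M\ \max_{u\in\cX_R^{j-1},\,v\in\cY_R^{M-j}}\|(a_je^{i\Phi})(u\,\cdot,\cdot\,v)\|.
\end{equation}
By \eqref{eq:affine} this applies to $K_{t,p,z}$ when $|t|\asymp R^M$. Up to unimodular functions of one variable, its restrictions are
\begin{equation}\label{eq:block}
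K_{t\chi(p,u)\chi^*(v,z),\,pu,\,vz}.
\end{equation}
Those occurring in \eqref{eq:fft} have frequency $\asymp R$.

\subsection{Stable decompositions}
Write $A\lessapprox B$ for $A\leq R^{o(1)}B$ as $R\to\infty$, uniformly in the kernels under discussion. Fix $0<\theta\leq1/2$. An \emph{amplitude} $a(x,y)$ has \emph{type} $(\omega,c)$ for $K$, where $c\leq1$, if
\[
\|aK\|\lessapprox\omega,\qquad\col(a)\lessapprox c,\qquad\row(a)\lessapprox1 .
\]
By \eqref{eq:fft}, types multiply under factorization.

\begin{definition}
Property $\mathrm P(\gamma)$ says the following. For every $K=K_{t,p,z}$ with $|t|\asymp R$, the constant function $1$ is a sum of $\lessapprox1$ amplitudes, each having a type with $\omega^{1-\theta}c^\theta\leq R^{-\gamma}$.
\end{definition}

Since $\|aK\|\leq\col(a)$, property $\mathrm P(\gamma)$ implies $\|K\|\lessapprox R^{-\gamma}$. For the same reason we may take the types to be \emph{normalized}: $c$ is a power of $2$ in $[R^{-\gamma}/2,1]$, and $\omega^{1-\theta}c^\theta=R^{-\gamma}$. There are $O(\log R)$ such types. After padding with zeros, we label the amplitudes of all kernels by one set of $\lessapprox1$ labels, so that the label determines the type.

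For $\varrho<1$, call $(t',p')$ \emph{$\varrho$-close} to $(t,p)$ if $|t'/t-1|\leq\varrho$ and $p'$ is within $\varrho$ of $p$. By bounded distortion, the maps $(t,p)\mapsto(t\chi(p,u),pu)$ send $\varrho$-close pairs to $O(\varrho)$-close pairs for small $\varrho$, uniformly in $u$.

\begin{lem}\label{lem:stable}
Assume $\mathrm P(\gamma)$. There is $\varrho=\varrho(R)\to0$ with $1/\varrho\lessapprox1$ such that the amplitudes for $K_{t,p,z}$ can be chosen with two further properties. They depend only on $(u_1,v_1)\in\cX_R\times\cY_R$. They have the same normalized types for every $K_{t',p',z}$ with $(t',p')$ $\varrho$-close to $(t,p)$.
\end{lem}
\begin{proof}
Let $\bar K(x,y)=K(u_1^+,v_1^-)$. Both $K/\bar K$ and its inverse are multipliers. Averaging over the sets where $(u_1,v_1)$ is constant commutes with multiplication by $\bar K$ and increases none of the three norms. So averaging preserves types, for all kernels of frequency $\asymp R$ at once. It therefore suffices to obtain the second property.

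Fix $m$ and put $R_1=R^{1/m}$. Factor $K_{t,p,z}$ into $m$ levels with blocks of scale $R_1$. Decompose each kernel \eqref{eq:block} by $\mathrm P(\gamma)$, with averaged amplitudes. Choosing one label at each level and multiplying gives a decomposition of $1$.

If $(t',p')$ is $1/R_1$-close to $(t,p)$, the corresponding kernels \eqref{eq:block} differ by multipliers $e^{if(x)G^{vz}(y)}$ with $f$ bounded. Hence \eqref{eq:fft} gives the required types for $K_{t',p',z}$ as well. Now let $m\to\infty$ sufficiently slowly with $R$.
\end{proof}

\subsection{Self-improvement}
\begin{prop}\label{prop:improve}
If $\mathrm P(\gamma)$ holds and $0\leq\gamma<(1-\theta)\kappa/2$, then $\mathrm P(\gamma')$ holds for some $\gamma'>\gamma$.
\end{prop}
\begin{proof}
Put $\eta=\kappa/2-\gamma/(1-\theta)$. Normalized types then satisfy
\begin{equation}\label{eq:omega}
\omega\geq R^{\eta-\kappa/2}.
\end{equation}
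Take $\eps$ from Proposition \ref{prop:thin}, and integers $n\geq3/(\eps\eta)$ and $N\geq n/\eps$. Choose $M$ so that words of $M-N-n$ blocks satisfy $\vartheta^{|w|}\leq R^{-2n}$.

Let $K=K_{t,p,z}$ with $|t|=R^M$. We decompose $1$ into $\lessapprox1$ amplitudes. The type of each will be a product of $M$ normalized types, with one of its two entries reduced by a factor $R^{-\eta/2}$. This gives $\mathrm P(\gamma+\theta\eta/(2M))$.

\emph{Step 1: making the blocks independent.} Choose a $\varrho^2$-net of $\lessapprox1$ points in the set of pairs $(s,p')$ with $|s|\asymp1$. Given a future $u_1u_2\cdots$, put $(s_1,p_1)=(1,p)$, and let $(s_{j+1},p_{j+1})$ be a net point nearest to $(Rs_j\chi(p_j,u_j),p_ju_j)$. For $j\leq M+1$, the pair $(s_j,p_j)$ is $O(\varrho^2)$-close to
\[
\big(R^{j-1}\chi(p,u_1\cdots u_{j-1}),\ pu_1\cdots u_{j-1}\big).
\]
There are $\lessapprox1$ sequences $(s_j,p_j)_{j\leq M+1}$. Fixing one restricts the future to a product set $\{u_j\in S_j,\ j\leq M\}$. We subdivide further so that each $r_i$ is constant up to a factor $2$ on each $S_j$.

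For each $j$ and each $v\in\cY_R^{M-j}$, apply Lemma \ref{lem:stable} to the parameters $(R^{1-j}s_jt\chi^*(v,z),p_j,vz)$. Choose one label for each $j$. We are reduced to a single product $\prod_ja_j$ with the following properties. The factor $a_j$ depends on the future only through $u_j$ and is supported on $S_j$. It has a normalized type $(\omega_j,c_j)$ for every kernel \eqref{eq:block} with $u\in S_1\cdots S_{j-1}$.

\emph{Step 2: removing large entries.} Let $a_j^\sharp$ be the part of $a_j$ where $|a_j|^2>R^{\kappa-\eta}c_j^2$. Each of its columns is supported on a set of measure $\lessapprox R^{\eta-\kappa}$. By Cauchy--Schwarz in each row, the square of the operator norm of $|a_j^\sharp|$ is
\[
\lessapprox\row(a_j)^2R^{\eta-\kappa}\lessapprox R^{-\eta}\omega_j^2 .
\]
So every product containing some $a_j^\sharp$ has the required gain, and $a_j-a_j^\sharp$ retains its type. We may thus assume $|a_j|^2\leq R^{\kappa-\eta}c_j^2$. For each past $y$, the measures
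\begin{equation}\label{eq:pi}
\pi_j(u)=R^{-o(1)}c_j^{-2}|a_j(u,y)|^2\mu(u)
\end{equation}
then satisfy the conditions for a chain.

\emph{Step 3: good and bad pairs.} Let $m\in[\eps n,n]$ be an integer. Let $b_m$, $\Omega_m$ and $C_m$ be the products of $a_j$, $\omega_j$ and $c_j$ over $j>M-m$. For $w\in S_1\cdots S_{M-m}$ and $v\in\cY_R^m$, put
\[
B_w(x,v)=b_m(x,v)\exp\big(it\chi(p,w)F^{pw}(x)G^z(v^-)\big),
\]
where $x$ now follows $w$. The amplitude $b_m$ does not depend on $w$. By \eqref{eq:fft},
\[
\|B_w\|\lessapprox\Omega_m,\qquad\col(B_w)\lessapprox C_m,\qquad\row(B_w)\lessapprox1 .
\]
Consider
\[
\|B_w^*B_w(\cdot,v)\|^2=\sum_{v'}\mu(v')\Big|\int\overline{B_w(x,v')}B_w(x,v)\,d\mu^+(x)\Big|^2 .
\]
Call $v'$ \emph{near} $v$ if $|G^z(v^-)-G^z(v'^-)|\leq1/R$. The last block of such a $v'$ lies in a set of measure $O(R^{-\kappa})$. Restricted to these columns, $|a_M|$ has operator norm $\lessapprox R^{-\kappa/2}\leq R^{-\eta}\omega_M$. By \eqref{eq:fft}, the near terms therefore contribute $\lessapprox R^{-2\eta}\Omega_m^2C_m^2$.

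Call $(w,v)$ \emph{good} if the other terms contribute at most $R^{-2\eta}\Omega_m^2C_m^2$, and \emph{bad} otherwise. Split $\prod a_j$ according to the largest $m$ for which $(w,v)$ is good, with one more piece on which every $m$ is bad. The condition for a given $m$ is a restriction of the rows of $a_{M-m}$ in each kernel \eqref{eq:block}. Such restrictions preserve types.

\emph{Step 4: the good pieces.} Let $\Pi_w$ be the spectral projector of $B_wB_w^*$ for the interval $(R^{-\eta}\Omega_m^2,\infty)$. Passing from $B_w$ to $\Pi_wB_w$ or $(1-\Pi_w)B_w$ increases none of the three norms. For rows this holds because $\Pi_wB_w=B_w\Pi_w'$, with $\Pi'_w$ the corresponding projector of $B_w^*B_w$. Moreover $\|(1-\Pi_w)B_w\|\leq R^{-\eta/2}\Omega_m$, while for good $(w,v)$
\[
\|\Pi_wB_w(\cdot,v)\|^2\leq R^\eta\Omega_m^{-2}\|B_w^*B_w(\cdot,v)\|^2\lessapprox R^{-\eta}C_m^2 .
\]
Dividing by the exponential in $B_w$ splits $b_m$, on the good columns, into two amplitudes. Their types for the restriction of $K$ to $[w]$ are $(R^{-\eta/2}\Omega_m,C_m)$ and $(\Omega_m,R^{-\eta/2}C_m)$. Apply Lemma \ref{lem:fft} with one of these as $a''$ and with the restricted product of the first $M-m$ factors as $a'$. This gives the required gain.

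\emph{Step 5: the bad piece.} We show that its column norm gains a factor $R^{-\eps n/2}$. Fix $y$ and freeze $u_{N+1},\dots,u_M$. The first $N$ blocks, with the measures \eqref{eq:pi}, the past $p$ and the future $(u_{N+1}\cdots u_M)^+$, form a chain. Let $B$ be the set of values of $\ell_1$ on the words for which every $m$ is bad. By Proposition \ref{prop:thin}, it suffices to prove that $B$ is thin on $[\eps n,n]$.

Fix $m$. Put $x_0=(u_{M-m+1}\cdots u_M)^+$ and $\lambda=t\chi(p,w)\sd(pw,x_0)$. Then $|\lambda|\asymp R^m$, and $\log|\lambda|=\ell_1+\mathrm{const}$ by \eqref{eq:ell}. By the choice of $M$, the function $F^{pw}/\sd(pw,x_0)$ is within $O(R^{-2n})$ of a function $\tilde F$ of the same form which does not depend on $u_1,\dots,u_N$. So the terms with $v'$ not near $v$ contribute $\lessapprox\mathcal E(\lambda)+R^{-2n}C_m^2$, where
\[
\mathcal E(\lambda)=\sum_{v'\text{ not near }v}\mu(v')\Big|\int\overline{b_m(x,v')}\,b_m(x,v)\,e^{i\lambda(G^z(v^-)-G^z(v'^-))\tilde F(x)}d\mu^+(x)\Big|^2 .
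\]
By \eqref{eq:omega} and $\kappa\leq1$, a bad pair must have $\mathcal E(\lambda)\gtrapprox R^{-2\eta}\Omega_m^2C_m^2$.

For $T\geq1$, a smooth majorant, Schur's test and \eqref{eq:frost} give
\[
\int_{-T}^T\Big|\int ge^{i\xi\tilde F}d\mu^+\Big|^2d\xi\lesssim\iint\frac{T|g(x)||g(x')|\,d\mu^+d\mu^+}{1+T^2|\tilde F(x)-\tilde F(x')|^2}\lesssim T^{1-\kappa}\|g\|_2^2 .
\]
Apply this to $g$ and to $g\tilde F$, and use Sobolev's inequality on the unit intervals $I$ covering $|\lambda|\lesssim R^m$. The differences of $G^z$ in $\mathcal E$ lie between $1/R$ and $C$ in modulus, so
\[
\sum_I\sup_I\mathcal E\lesssim R^{1+m(1-\kappa)}\row(b_m)^2\col(b_m)^2\lessapprox R^{1+m(1-\kappa)}C_m^2 .
\]
By \eqref{eq:omega}, $\Omega_m^2\geq R^{m(2\eta-\kappa)}$. Hence the bad values of $\lambda$ lie in $\lessapprox R^{1+2\eta+(1-2\eta)m}$ unit intervals. Since $m\geq3/\eta$ and $\eta\leq1/2$, the set $B$ is covered by $R^{(1-\eta)m}$ intervals of length $R^{-m}$.
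\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fup}]
Property $\mathrm P(0)$ holds with the single amplitude $1$. The set of $\gamma$ for which $\mathrm P(\gamma)$ holds is closed, because losses $R^{o(1)}$ are allowed. By Proposition \ref{prop:improve} it contains $(1-\theta)\kappa/2$. Let $\theta\to0$.
\end{proof}

\section{Exponential Mixing}\label{sec:mix}

\subsection{The logarithmic phase}
For large real $|b|$, put $\mathsf K(x,y)=|\alpha_y(\bv_x)|^{-ib}$ if $yx$ is admissible, and $\mathsf K(x,y)=0$ otherwise.

\begin{lem}\label{lem:log}
For every non-empty word $u$ and small $\eps>0$,
\[
\|\mathbf 1_{[u]}\mathsf K\|\lesssim_\eps\mu(u)^{1/2}(|b|r(u))^{-\kappa/2+\eps}.
\]
\end{lem}
\begin{proof}
Up to the factor $\mu(u)^{1/2}$, we must bound the kernel with phase $-b\Lambda_1(y,u,x)$. We may assume $|b|r(u)=R^M\geq1$, where $M$ is a large fixed integer. By Lemma \ref{lem:box}, the families $\cX_R^j\times\cY_R^{M-j}$ are flat.

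Each kernel on the right of \eqref{eq:fft} corresponds to a word $w$ containing $u$ and $M-1$ further blocks, with $|b|r(w)\asymp R$. For large $M$ we have $R\vartheta^{|w|}\lesssim1$. By Lemma \ref{lem:box}, that kernel is then a multiplier times some $K_{t,p,z}$ with $|t|\asymp R$. Apply Theorem \ref{thm:fup} to each of the $M$ factors.
\end{proof}

\subsection{Transfer operators}
Put $\beta_0=\kappa q_-/2$. Fix $0<\beta<\beta_0$, and let $\nu=\beta/q_-<\kappa/2$. For $s\in\mathbb C$ with imaginary part $b$ and $-\beta\leq\Re s\leq1$, define
\[
\cL_{s,w}f(x)=e^{\psi_w(x)}\|w\bv_x\|^{-s}f(wx),\qquad\cL_s=\sum_{|w|=1}\cL_{s,w}.
\]
By \eqref{eq:loop},
\begin{equation}\label{eq:branch}
\|\cL_{s,w}f\|_\cC\lesssim(1+|b|)^{1/2}\mu(w)r(w)^{-\nu}\|f(w\,\cdot)\|_\cC .
\end{equation}
If $f$ vanishes at $w^+$, then $\|f(w\,\cdot)\|_\cC\lesssim r(w)^{1/2}\|f\|_\cC$. So $\cL_s^n$ is within $O_s(\vartheta^{(1/2-\nu)n})$ of an operator of finite rank. Thus $1-\cL_s$ is Fredholm of index $0$ on $\cC$. It is injective for $\Re s>0$, since $\cL_s^n\to0$ in the supremum norm. Its inverse is therefore meromorphic for $\Re s>-\beta_0$.

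\begin{prop}\label{prop:res}
For $-\beta\leq\Re s\leq1$ and large $|b|$, we have $\|(1-\cL_s)^{-1}\|_{\cC\to\cC}\lesssim|b|^2$.
\end{prop}
\begin{proof}
Let $\cY=\cY_{|b|}$ and $\cQ=\sum_{w\in\cY}\cL_{s,w}$. Let $\mathcal P$ be the sum of $\cL_{s,w}$ over the proper suffixes of words in $\cY$, with the empty suffix contributing the identity. Then $\mathcal P(1-\cL_s)=1-\cQ$. Define a seminorm by
\[
\|f\|_b^2=\sum_{w\in\cY}\mu(w)\|f(w\,\cdot)\|_\cC^2\lesssim\|f\|_\cC^2 .
\]
By \eqref{eq:branch}, $\|\mathcal P\|\lesssim|b|$ and $\|\cQ f\|_\cC\lesssim|b|\,\|f\|_b$. It therefore suffices to show that $\|\cQ f\|_b\leq\frac12\|f\|_b$.

For $w^-=p_jw$ we have
\[
\|w\bv_x\|=\|\alpha_{p_j}w\|\,|\alpha_{w^-}(\bv_x)|\big/|\alpha_{p_j}(\bv_{wx})| .
\]
The denominator varies by $O(r(u)/|b|)$ for $x\in[u]$. Hence
\[
\cQ f(x)=\sum_{w\in\cY}\mu(w)\mathsf K(x,w^-)f_w(x),\qquad
\mathsf N^2:=\sum_w\mu(w)\|f_w\|_\cC^2\lesssim|b|^{2\nu}\|f\|_b^2 .
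\]
We claim that, for any points $x_v\in[v]$ and uniformly smooth functions $\Psi_v$,
\begin{equation}\label{eq:sample}
\sum_{v\in\cY}\mu(v)\Big|\sum_{w\in\cY}\mu(w)\mathsf K(x_v,w^-)\Psi_v(\alpha_{w^-})f_w(x_v)\Big|^2\lesssim|b|^{-\kappa+2\eps}\mathsf N^2 .
\end{equation}

Split the words $v$ into boundedly many families with disjoint cylinders. For $x\in[v]$ and $y$ ending with $w$, the ratio $\mathsf K(x_v,w^-)\Psi_v(\alpha_{w^-})/\mathsf K(x,y)$ is uniformly smooth in the bounded variable $(\alpha_{w^-},b(\alpha_y-\alpha_{w^-}))$. So it is a multiplier.

Let $1\leq2^j\leq c|b|$ and $u\in\cX_{2^j}$. For small $c$, the condition $x_v\in[u]$ implies $[v]\subset[u]$. By Lemma \ref{lem:log}, the matrix $\mathsf K(x_v,w^-)\Psi_v(\alpha_{w^-})$, restricted to these $v$, has norm $\lesssim\mu(u)^{1/2}(2^{-j}|b|)^{-\kappa/2+\eps}$.

By telescoping, $f_w=\sum_jf_{w,j}+O(|b|^{-1/2}\|f_w\|_\cC)$, where $f_{w,j}$ is constant on the cylinders of $\cX_{2^j}$ and is $O(2^{-j/2}\|f_w\|_\cC)$. Summing squares over $u$, the $j$-th term contributes $\lesssim2^{-j/2}(2^{-j}|b|)^{-\kappa/2+\eps}\mathsf N$ to the square root of the left side of \eqref{eq:sample}. Since $\kappa\leq1$, summing over $j$ proves the claim.

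With $\Psi_v=1$, the claim controls the suprema in $\|\cQ f\|_b$. For the oscillations, choose for each $v$ a word $u$ and points $x,x'\in[vu]$. Then
\begin{multline*}
\cQ f(x)-\cQ f(x')=\sum_w\mu(w)\mathsf K(x,w^-)\big(f_w(x)-f_w(x')\big)\\
+\sum_w\mu(w)\mathsf K(x',w^-)\Big(\frac{\mathsf K(x,w^-)}{\mathsf K(x',w^-)}-1\Big)f_w(x').
\end{multline*}
The first sum is $O(r(u)^{1/2}|b|^{-1/2}\mathsf N)$. In the second, the bracket is $r(u)$ times a uniformly smooth function of $\alpha_{w^-}$, so \eqref{eq:sample} applies. Thus $\|\cQ f\|_b\lesssim|b|^{\nu-\kappa/2+\eps}\|f\|_b$, which suffices for small $\eps$.
\end{proof}

Consequently $(1-\cL_s)^{-1}$ has finitely many poles in $\Re s\geq-\beta$. The only one on the imaginary axis is $0$. Indeed, if $\cL_{ib}f=f\neq0$, the maximum principle shows that $|f|$ is constant and $e^{-ib\tau}f=f\circ\sigma$. Then $\cL_{ikb}f^k=f^k$ for all $k$, and Proposition \ref{prop:res} forces $b=0$.

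\subsection{Correlations}
We follow Pollicott's Laplace transform argument \cite{Pol}, keeping track of the width of the strip.

\begin{proof}[Proof of the expansion in Theorem \ref{B}]
Increasing $\beta$ slightly, we assume that no pole has real part $-\beta$. Let $\Theta$ be a smooth function equal to $0$ near $-\infty$ and to $1$ near $+\infty$. Lift $H_i$ to the coordinates $(p,x,u)$ and multiply by $\Theta(u)-\Theta(u-\tau(x))$. The resulting function $\tilde H_i$ has bounded support in $u$, and its translates sum to $H_i$. For large $t$ the correlation is therefore a constant times
\[
\sum_{n\geq1}\iint\tilde H_1(p,x,u)\,\tilde H_2\big(\sigma^n(p,x),u+t-\tau_n(x)\big)\,du\,d\mu ,
\]
where $\tau_n$ is the Birkhoff sum of $\tau$.

By telescoping, write $\tilde H_2=\sum_{k\geq1}H_{2,k}$, where $H_{2,k}$ depends on the past only through its last $k$ edges $w$ and is $O(r(w))$. For given $x$ and $t$ only boundedly many $n$ contribute, and these have $\tau_n=t+O(1)$. By \eqref{eq:loop}, the terms with $k>n$ sum to $O(e^{-q_-t})$, which is acceptable.

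For $\Re s>0$, the two-sided Laplace transform in $t$ of the terms with $k\leq n$ is $\int g_s\,(1-\cL_s)^{-1}f_s\,d\mu^+$. Here $f_s(x)$ is the conditional expectation of $\int e^{su}\tilde H_1\,du$ given the future, and
\[
g_s=\sum_{k\geq1}e^{-s\tau_k}\int e^{-su}H_{2,k}(\sigma^k\,\cdot,u)\,du .
\]
The $k$-th term of $g_s$ is a function of the future of size $O(\vartheta^{(1-\nu)k})$. So $g_s$ is bounded and holomorphic in the strip.

Given $x$, the past ends with $w$ with probability $e^{\psi_w(x)}$. The Gibbs property and integration by parts in $u$ therefore give $\|f_s\|_\cC\lesssim(1+|b|)^{-4}$. By Proposition \ref{prop:res} we may invert the transform and move the contour to $\Re s=-\beta$. This produces exponential polynomials from the finitely many poles, and an error $O(e^{-\beta t})$. Since correlations are bounded and $\mu_U$ is ergodic, the pole at $0$ contributes $\int H_1\,d\mu_U\int H_2\,d\mu_U$.
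\end{proof}

\section{Zeta Functions and Orbit Counting}\label{sec:zeta}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\zeta_0$ be the zeta function of the shift with weight $\psi-s\tau$. It differs from $\zeta_{\Gamma,U}(\Pr(U)+s)$ by finitely many factors $(1-e^{-(s+\Pr(U)-U_\gamma)\lambda_1(\gamma)})^{\pm1}$. We have $\Pr(U)-U_\gamma\geq\kappa q_-=2\beta_0$, so these factors have bounded logarithmic derivative in $\Re s\geq-\beta$.

We use the telescoping argument of Ruelle and Haydn \cite{Hay}. Choose $x_w\in[w]$, equal to $www\cdots$ when $w$ is a loop. Put $\delta_wf=f(x_w)-f(x_{\hat w})$, where $\hat w$ is $w$ without its last edge, and omit the second term if $|w|=1$. For $\Re s>0$,
\[
-\frac{\zeta_0'}{\zeta_0}(s)=\sum_{n\geq1}\sum_{|w|=n}\cL_s^n(\tau\mathbf 1_{[w]})(x_w)=\sum_{|w|\geq1}\delta_w\big((1-\cL_s)^{-1}\cL_{s,w}\tau\big).
\]
We have $|\delta_wf|\lesssim r(w)^{1/2}\|f\|_\cC$ and $\sum_w\mu(w)r(w)^{1/2-\nu}<\infty$. By \eqref{eq:branch}, the last series converges throughout the strip, away from the finitely many poles of $(1-\cL_s)^{-1}$. This proves the theorem. It also shows that the logarithmic derivative is $O(|b|^{5/2})$ for large $|b|$.
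\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $N^*(t)$ be the sum of $\lambda_1(\gamma)$ over primitive classes $[\gamma]$ and integers $k\geq1$ with $k\lambda_1(\gamma)\leq t$. Its Laplace transform is $-\zeta_{\Gamma,0}'(s)/(s\zeta_{\Gamma,0}(s))$. Choose $\beta\in(7\beta_0/8,\beta_0)$ such that no zero or pole has real part $h-\beta$. This real part is positive, since $\beta_0\leq h/2$.

Convolve $N^*$ with a smooth probability density supported in $[-\rho,\rho]$, and move the inversion contour to $\Re s=h-\beta$. By the bound just proved, the remaining integral is $O(\rho^{-5/2}e^{(h-\beta)t})$. As $N^*$ is monotone, removing the smoothing costs $O(\rho e^{ht})$. With $\rho=e^{-\beta_0t/4}$ we find
\[
N^*(t)=\sum_jm_j\frac{e^{s_jt}}{s_j}+O\big(e^{(h-\beta_0/4)t}\big).
\]
The terms with $k\geq2$ contribute $O(e^{ht/2})$. Partial summation finishes the proof.
\end{proof}

\section{Examples}\label{sec:ex}

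\subsection{Irreducible subgroups}
\begin{proof}[Proof of Theorem \ref{B}(1)]
A level set of $F_i^p$ is mapped by $\bigwedge^i\xi^i$ into a hyperplane. A non-empty open subset of a limit set has the same span as the whole limit set \cite[\S4.4]{DMS}. So, by irreducibility, $F_i^p$ is not constant on $I_j^+$. By compactness there are $l$ and $c>0$ such that, for each $p$ and each interval of length $c$, some cylinder of length $l$ following $p$ has $F_i^p$-image disjoint from that interval.

Let $J$ have length $\rho'$. By \eqref{eq:affine}, every word $w$ with $r_i(w)\geq C\rho'$ has an extension by $l$ edges whose image misses $J$. This extension carries a definite proportion of $\mu(w)$.

The words $u$ in Definition \ref{def:nc} have length at least $c\log(1/\rho)-C$, and their cylinders have bounded overlap. All their prefixes of length at most $|u|-C'$ satisfy $r_i\geq C\rho'$. Iterating, their total weight is $O(\rho^\kappa)$ for some $\kappa>0$. The argument for $G_i$ is dual.
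\end{proof}

\subsection{Hitchin subgroups}
\begin{proof}[Proof of Theorem \ref{B}(2) and of Theorem \ref{A}]
The function $F_i^p$ extends to $\partial_\infty\Gamma\setminus\{p\}$, and \eqref{eq:affine} remains valid. It is an affine coordinate of the line $\xi^i(x)\cap\xi^{d-i+1}(p)$ in the plane $\xi^{d-i+1}(p)/\xi^{d-i-1}(p)$. So (H) says that each $F_i^p$ is injective. Likewise, (H) for the index $d-i$ says that $G_i^z$ is injective.

Let $u,u'$ be words following $p$, neither a prefix of the other. By disjointness of interiors, the boundary points $u^{-1}\cdot u^+$ and $u^{-1}\cdot u'^+$ are at distance at least some small fixed $c_0$. Let $w$ be the shortest prefix of $u$, possibly empty, for which $w^{-1}\cdot u^+$ and $w^{-1}\cdot u'^+$ are at distance at least $c_0$.

If $w$ is non-empty, this distance is $O(c_0)$. In either case both points are at a definite distance from $pw$. Injectivity, compactness and \eqref{eq:affine} now give
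\[
|F_i^p(u^+)-F_i^p(u'^+)|\gtrsim r_i(w)\gtrsim r_i(u).
\]
Each word counted in Definition \ref{def:nc} has $F_i^p(u^+)$ within $O(\rho')$ of $J$, and only boundedly many of its prefixes are counted. So the number of such words is bounded. The same holds for $G_i$.

By \eqref{eq:loop}, $\mu(u)\lesssim r(u)^{\kappa_U}$. Also $\kappa_U>0$, because $\mu(u)$ decays exponentially in $|u|$ while $r(u)\gtrsim C^{-|u|}$. This proves (2).

Hitchin subgroups are Borel Anosov and have property (H) \cite{Lab}. The latter also follows from positivity of the limit map \cite{FG}, since a totally positive unipotent matrix has non-zero entries next to the diagonal. The Anosov property gives $q_->0$, and Theorem \ref{A} follows.
\end{proof}

\subsection{Values of the gap}
Suppose that $\Gamma$ is the image of a torsion-free uniform lattice under the irreducible representation $\SL(2,\R)\to\SL(V)$. Then $q_-=q_+=h=2/(d-1)$, so $\beta_0=h/2$ for $U=0$. Here $\zeta_{\Gamma,0}(s)=Z(s/h+1)/Z(s/h)$, where $Z$ is the Selberg zeta function. It has infinitely many poles on $\Re s=h/2$. Theorem \ref{C} is thus optimal on the Fuchsian locus in every dimension.

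Next let $d=3$, so that a Hitchin subgroup divides a strictly convex domain. By \cite{Gui}, the optimal H\"older regularity of its boundary is
\[
\alpha=\inf_{\gamma\neq e}\frac{\lambda_1-\lambda_3}{\lambda_1-\lambda_2}(\gamma)\in(1,2].
\]
Replacing $\gamma$ by $\gamma^{-1}$ shows that the supremum of the same ratio is $\alpha/(\alpha-1)$. Since $3\lambda_1=(\lambda_1-\lambda_2)+(\lambda_1-\lambda_3)$, we obtain for $U=0$
\[
\beta_0=\frac h2\cdot\frac{\alpha^2-1}{2\alpha-1}.
\]

Finally, for $d=2$ property (H) is automatic and $q\equiv2$. Then $\beta_0=\frac12(\Pr(U)-\sup_\gamma U_\gamma)$. For $U=0$ this is the gap predicted in \cite{JN}.

\begin{thebibliography}{DMS24}
\bibitem[BD17]{BD} J.~Bourgain and S.~Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. \textbf{27} (2017).
\bibitem[Bou10]{Bou} J.~Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010).
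\bibitem[BPS19]{BPS} J.~Bochi, R.~Potrie and A.~Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. \textbf{21} (2019).
\bibitem[BR75]{BR} R.~Bowen and D.~Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. \textbf{29} (1975).
\bibitem[CD26]{CD} A.~Cohen and S.~Dyatlov, \emph{A $1/40$ spectral gap for surfaces with $\delta=1/2$}, arXiv:2609.30261.
\bibitem[CS24]{CS} M.~Chow and P.~Sarkar, \emph{Exponential prime orbit theorems for Anosov subgroups}, arXiv:2408.11274.
\bibitem[CT20]{CT} R.~Canary and K.~Tsouvalas, \emph{Topological restrictions on Anosov representations}, J. Topol. \textbf{13} (2020).
\bibitem[DJ17]{DJ} S.~Dyatlov and L.~Jin, \emph{Resonances for open quantum maps and a fractal uncertainty principle}, Comm. Math. Phys. \textbf{354} (2017).
\bibitem[DMS24]{DMS} B.~Delarue, D.~Monclair and A.~Sanders, \emph{Locally homogeneous Axiom A flows I: projective Anosov subgroups and exponential mixing}, arXiv:2403.14257.
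\bibitem[Dol98]{Dol} D.~Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. \textbf{147} (1998).
\bibitem[DZ16]{DZa} S.~Dyatlov and J.~Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. \textbf{26} (2016).
\bibitem[DZ20]{DZw} S.~Dyatlov and M.~Zworski, \emph{Fractal uncertainty for transfer operators}, Int. Math. Res. Not. (2020).
\bibitem[EMO05]{EMO} A.~Eskin, S.~Mozes and H.~Oh, \emph{On uniform exponential growth for linear groups}, Invent. Math. \textbf{160} (2005).
\bibitem[FG06]{FG} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES \textbf{103} (2006).
\bibitem[Gui05]{Gui} O.~Guichard, \emph{Sur la r\'egularit\'e H\"older des convexes divisibles}, Ergodic Theory Dynam. Systems \textbf{25} (2005).
\bibitem[Hay90]{Hay} N.~Haydn, \emph{Meromorphic extension of the zeta function for Axiom A flows}, Ergodic Theory Dynam. Systems \textbf{10} (1990).
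\bibitem[JN12]{JN} D.~Jakobson and F.~Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. \textbf{22} (2012).
\bibitem[Lab06]{Lab} F.~Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. \textbf{165} (2006).
\bibitem[Li21]{Li} J.~Li, \emph{Discretized sum-product and Fourier decay in $\R^n$}, J. Anal. Math. \textbf{143} (2021), arXiv:1811.06852.
\bibitem[Li22]{Li2} J.~Li, \emph{Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).
\bibitem[Pol85]{Pol} M.~Pollicott, \emph{On the rate of mixing of Axiom A flows}, Invent. Math. \textbf{81} (1985).
\bibitem[PP90]{PP} W.~Parry and M.~Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque \textbf{187--188} (1990).
\bibitem[PS24]{PS} M.~Pollicott and R.~Sharp, \emph{Zeta functions in higher Teichm\"uller theory}, Math. Z. \textbf{306} (2024).
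\bibitem[Rat69]{Rat} M.~Ratner, \emph{Markov decomposition for an U-flow on a three-dimensional manifold}, Mat. Zametki \textbf{6} (1969).
\bibitem[Shm19]{Shm} P.~Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. \textbf{189} (2019).
\bibitem[Sto11]{Sto} L.~Stoyanov, \emph{Spectra of Ruelle transfer operators for Axiom A flows}, Nonlinearity \textbf{24} (2011).
\end{thebibliography}
\end{document}
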